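\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\fr}{\mathrm f}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Sharp transition for the integer-valued membrane model]{A Sharp Phase Transition for the Two-Dimensional Integer-Valued Membrane Model}
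\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cipriani, Dan and Hazra proved that the two-dimensional integer-valued membrane model delocalises at sufficiently high temperature. We show that it has a sharp transition at an inverse temperature $\beta_c\in(0,\pi/4]$. Consider a box of size $L$ with zero boundary conditions. For every $\beta<\beta_c$, the variance of $m(x)-m(0)$ has the Gaussian order $|x|^2\log L$ for $|x|$ up to a power of $L$, and the variance of $m(0)$ grows polynomially. For every $\beta>\beta_c$, these variances are at most logarithmic in $|x|$ and in $L$, respectively. With free boundary conditions, the height variance is of order $L^2$ if and only if $\beta\le\beta_c$. The proofs rest on a multiscale correlation inequality.
\end{abstract}
\maketitle

\section{Introduction}

The integer-valued membrane model on $\Lambda_L=[-L,L]^2\cap\Z^2$ is the random function $m:\Z^2\to\Z$, vanishing off $\Lambda_L$, with law proportional to
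\[
\exp\Big[-\frac\beta2\sum_{x\in\Z^2}(\Delta m(x))^2\Big],
\qquad \Delta m(x)=\sum_{y\sim x}(m(y)-m(x)).
\]
We denote its expectation by $\E^0_{\beta,L}$ and put
\[
V_{\beta,L}(x)=\E^0_{\beta,L}\big[(m(x)-m(0))^2\big].
\]
With real heights the field is Gaussian. Its variance at the origin is then of order $L^2/\beta$, and its increments have variance of order $\beta^{-1}|x|^2\log L$ for $1\le|x|\le\sqrt L$.

Cipriani, Dan and Hazra \cite[Theorem 2.8]{CDH} proved that
\begin{equation}\label{CDH}
\E^0_{\beta,L}[m(0)^2]\asymp L^2/\beta\qquad\text{for all sufficiently small }\beta.
\end{equation}
Their proof adapts the Fr\"ohlich--Spencer expansion \cite{FS} and is confined to high temperature. Our aim is to prove delocalisation all the way to a critical point, and to control the model beyond that point.

In physics this is Nelson's Laplacian roughening model \cite{Nel}, which is dual to a model of two-dimensional melting. The theory of Halperin, Nelson and Young \cite{NH,Y} predicts that the membrane-like phase ends when the slopes lock to integers. It also predicts that Young's modulus is at least $16\pi$ in that phase. Simulations have been interpreted both as a first-order transition \cite{JK} and as a continuous one \cite{RCMS}.

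More is known for gradient interactions. Lammers \cite{Lam} proved a dichotomy between localisation and logarithmic delocalisation. For finite-range discrete Gaussian gradient models, \cite{OAI} defines an effective temperature through free boxes and shows that it is zero or at least $8\pi$. That paper proves localisation in the first case, and in the second it passes to zero boundary conditions by an exploration argument. For the membrane, $\Delta^2$ has off-diagonal entries of both signs, so the FKG lattice condition fails, and we know of no analogue of such explorations.

We prove that there is $\beta_c\in(0,\pi/4]$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For every $\beta<\beta_c$ and $0<a<2\beta_c/\pi$,
\[
V_{\beta,L}(x)\asymp|x|^2\log L\quad(1\le|x|\le L^a),
\qquad \E^0_{\beta,L}[m(0)^2]\ge cL^{2a}.
\]
Moreover, $\liminf_L V_{\beta,L}(e_1)/\log L\ge1/(12\pi^2)$, however close $\beta$ is to $\beta_c$ (Theorem~\ref{T:rough}).
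\item For every $\beta>\beta_c$, the slopes have finite susceptibility, and
\[
V_{\beta,L}(x)\le C\log(2+|x|),\qquad \E^0_{\beta,L}[m(0)^2]\le C\log L
\]
(Theorem~\ref{T:locked}).
\item With free boundary conditions, the height variance is of order $L^2$ for $\beta\le\beta_c$ and is $O(\log L)$ for $\beta>\beta_c$ (Theorem~\ref{T:free}).
\end{enumerate}

These results fall short of the order $L^2$ under zero boundary conditions for all $\beta<\beta_c$. In that setting, \eqref{CDH} remains the better bound on $m(0)$ for small $\beta$. We make no claim for zero boundary conditions at $\beta_c$, and we do not decide whether logarithmic growth actually occurs above $\beta_c$.

Here is the idea of the proofs. Let $Y$ be $2\pi$ times an average of a slope over a block of size $r$. We move $Y$ by small symmetric steps to a microscopic average, and apply an inequality of Ginibre--Lebowitz type \cite{Gin,Leb} at each step. Suppose that the slope variance grows more slowly than $\pi^{-2}\log r$. Then the $r^2$ available positions outweigh the losses along the way, and the total influence of the variables $\cos Y$ on an observable is bounded by its derivative in $\beta$.

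We use this bound with two observables. Applied to $\cos Y$ itself, it forces the slopes to lock, which leads to (ii). Applied to the squared mean curvature of a free box, it shows that a box which bends easily has rough slopes in its interior. A surface-order estimate then gives (i).

The definition of an effective temperature through free boxes, the central limit theorem in Lemma~\ref{L:limit}, and the scheme ``gap, then localisation'' have gradient counterparts in \cite{OAI}. The multiscale inequality, and its use to reach zero boundary conditions, are the main contributions of this paper.

\smallskip\noindent\emph{Structure of the paper.}
The theorems are stated in Section~\ref{S:main}, and the multiscale inequality is proved in Section~\ref{S:multi}. Section~\ref{S:upper} treats (ii) and (iii), and Section~\ref{S:lower} treats (i). The appendices cover discrete Gaussians, free squares and a contour argument.

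\section{Main results}\label{S:main}

Let $D_if(x)=f(x+e_i)-f(x)$. A \emph{term} is a triple $\alpha=(i,j,x)$ with $i,j\in\{1,2\}$ and $x\in\Z^2$. We write $\ell_\alpha=\ell_{ij}(x)=D_iD_jm(x)$. Summation by parts gives $\sum_x(\Delta m(x))^2=\sum_\alpha\ell_\alpha^2$ for finitely supported $m$. For a square $Q\subset\Z^2$, let $\cE(Q)$ be the set of terms that involve only heights in $Q$. Put $Q_n=\{1,\dots,n\}^2$.

\begin{definition}[Free boundary conditions]
The law $\Pp^\fr_{\beta,Q}$ on $\Z^Q$ modulo integer affine functions is proportional to $\exp[-\frac\beta2\sum_{\alpha\in\cE(Q)}\ell_\alpha^2]$.
\end{definition}

For a real $2\times2$ matrix $\tau$, set
\[
X_n(\tau)=\frac1n\sum_{(i,j,x)\in\cE(Q_n)}\tau_{ij}\ell_{ij}(x),
\qquad B_\beta(\tau)=\lim_{n\to\infty}\Var^\fr_{\beta,Q_n}X_n(\tau).
\]
The limit exists by Lemma~\ref{L:limit} and is a non-negative quadratic form. Define the \emph{effective temperature} $T$ by
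\[
\Gamma_\beta(p)=\inf\{B_\beta(\tau):p\cdot\tau p=1\},
\qquad T(\beta)=\frac1{2\pi}\int_0^{2\pi}\Gamma_\beta(\cos t,\sin t)\,dt.
\]
By the same lemma, $T$ is non-increasing and left-continuous, and $T(\beta)\le1/\beta$. Set
\[
\beta_c=\sup\{\beta>0:T(\beta)\ge4/\pi\},\qquad\sup\varnothing=0.
\]
Under free boundary conditions we measure the central height relative to the corners:
\[
h_L=m(0)-\tfrac14\sum m(\pm L,\pm L).
\]

\begin{theorem}\label{T:free}
We have $0<\beta_c\le\pi/4$. If $\beta\le\beta_c$, then $T(\beta)\ge4/\pi$ and
\[
\frac1{4\pi}\le\liminf_{L\to\infty}\frac{\E^\fr_{\beta,\Lambda_L}[h_L^2]}{L^2}
\le\limsup_{L\to\infty}\frac{\E^\fr_{\beta,\Lambda_L}[h_L^2]}{L^2}\le\frac C\beta.
\]
If $\beta>\beta_c$, then $T(\beta)=0$ and $\E^\fr_{\beta,\Lambda_L}[h_L^2]\le C_\beta\log L$ for $L\ge2$.
\end{theorem}

In the melting picture, $4\pi^2T$ plays the role of Young's modulus, so $4/\pi$ corresponds to $16\pi$. The next two theorems show that $\beta_c$ is also the critical point for zero boundary conditions.

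\begin{theorem}\label{T:locked}
Let $\beta>\beta_c$. There is $C_\beta$ such that, for all $L\ge2$, $i\in\{1,2\}$ and finitely supported $f$,
\begin{equation}\label{susc}
\E^0_{\beta,L}[\langle f,D_im\rangle^2]\le C_\beta\|f\|_2^2.
\end{equation}
Moreover, $V_{\beta,L}(x)\le C_\beta\log(2+|x|)$ for all $x$, and $\E^0_{\beta,L}[m(0)^2]\le C_\beta\log L$.
\end{theorem}

Put $a_c=2/(\pi T(\beta_c))$, so that $2\beta_c/\pi\le a_c\le1/2$.

\begin{theorem}\label{T:rough}
Let $\beta<\beta_c$ and $0<a<a_c$. There are $c,C>0$ such that, for $L\ge2$ and $1\le|x|\le L^a$,
\begin{equation}\label{rough1}
c|x|^2\log L\le V_{\beta,L}(x)\le C|x|^2\log L,
\qquad \E^0_{\beta,L}[m(0)^2]\ge cL^{2a}.
\end{equation}
Furthermore,
\begin{equation}\label{rough2}
\liminf_{L\to\infty}\frac{V_{\beta,L}(e_1)}{\log L}\ge\frac1{12\pi^2},
\qquad\limsup_{L\to\infty}\frac{\E^0_{\beta,L}[m(0)^2]}{L}>0.
\end{equation}
\end{theorem}

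The estimate \eqref{CDH} is used only to show that $\beta_c>0$.

\section{A multiscale inequality}\label{S:multi}

\subsection{Discrete Gaussians}
A \emph{discrete Gaussian} is a random point $\xi$ of a lattice $\cL$ with weight $e^{-\mathsf Q(\xi)/2}$, where $\mathsf Q$ is a positive-definite quadratic form. The letters $X,Y,W$ denote real linear functionals of $\xi$. We put $\phi(Y)=\E\cos Y$ and write $\partial_W$ for the derivative in $Y$ in the direction $W$.

The next lemma collects known facts; see \cite{Gin,RSD} and \cite[Proposition 2.5]{CDH}. A proof is included in Appendix~\ref{A:gauss}.

\begin{lemma}\label{L:basic}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Any two functions of the forms $\cos Y$, $-X^2$, $-\cosh X$ have non-negative covariance. Their expectations do not decrease when $\cL$ is replaced by a sublattice, or when a non-negative quadratic form is added to $\mathsf Q$.
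\item We have $\phi>0$, and the form $\mathsf M_Y(X,W)=\partial_X\partial_W\log\phi(Y)+\Cov(X,W)$ is positive semidefinite. Also,
\begin{gather}
\E e^X\ge e^{\Var X/2},\qquad\phi(X)\ge e^{-\Var X/2},\qquad
\phi(Y+W)\ge\phi(Y)^2e^{-\Var W},\label{phi}\\
\Var(\cos Y)\ge\tfrac12(1-\phi(Y)^2)^2.\label{varcos}
\end{gather}
\item \textup{(Gaussian domination.)} If $\mathsf Q(\xi)=\beta\|\xi\|_2^2$ and $X=\langle w,\xi\rangle$, then $\Var X\le2\log\E e^X\le\|w\|_2^2/\beta$.
\end{enumerate}
\end{lemma}

Under $\Pp^\fr_{\beta,Q}$, the vector $(\ell_\alpha)$ is a discrete Gaussian on a sublattice $\cL_Q$ of $\Z^{\cE(Q)}$. Part (a) gives three comparisons, which we use freely.
\begin{itemize}[leftmargin=*]
\item Raising $\beta$ lowers variances and raises $\phi$.
\item \emph{Cutting.} Replace $\cL_Q$ by the product of the lattices of some disjoint subsquares, with one copy of $\Z$ for each remaining term. The factors become independent, variances and Laplace transforms increase, and $\phi$ decreases.
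\item Variances under zero boundary conditions increase with the domain. For functionals of $(\ell_\alpha)$, the variances in $\Lambda_L$ are at most the free variances in any square containing $\Lambda_{L+2}$.
\end{itemize}

Write $s=D_1m$. In a square $Q$, this slope is defined on $Q^-=Q\cap(Q-e_1)$, and $D_is=\ell_{1i}$. If $\sum_x\rho(x)\in\Z$, then $Y=2\pi\langle\rho,s\rangle$ is congruent modulo $2\pi$ to the linear functional $2\pi\langle\rho,s-s(x_0)\rangle$ on $\cL_Q$. Hence every statement about $\cos Y$ or $\cos(Y+W)$ applies to such $Y$.

\subsection{Influences}
Let $\xi'$ be an independent copy of $\xi$, and set $U=\xi+\xi'$ and $U'=\xi-\xi'$. The pair $(U,U')$ ranges over the pairs of lattice points that are congruent modulo $2\cL$, and its weight factorises. Thus, as in \cite{RSD},
\begin{equation}\label{dup}
U\text{ and }U'\text{ are i.i.d.\ given their common class modulo }2\cL.
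\end{equation}

We now work under $\Pp^\fr_{\beta,Q}$ with $\beta\ge\beta_0>0$. Fix an observable $Z=\cos Y_*$ or $Z=-X^2$, and define
\[
g(Y)=\Cov(Z,\cos Y),\qquad q(W)=-\Cov(Z,W^2),\qquad
\cD=\sum_{\alpha\in\cE(Q)}q(\ell_\alpha)=2\frac{d}{d\beta}\E Z.
\]
We have $Z(\xi)-Z(\xi')=-\zeta(U)\zeta(U')$, with $\zeta=\sqrt2\sin(Y_*/2)$ or $\zeta=X$. By \eqref{dup}, the form
\[
[F,G]=\E[\zeta(U)F(U)\zeta(U')G(U')]
\]
is symmetric and positive semidefinite. Moreover,
\[
g(Y)=[\sin\tfrac Y2,\sin\tfrac Y2]\ge0,\qquad q(W)=\tfrac12[W,W]\ge0.
\]

The first lemma comes from an infinitesimal version of an inequality of Lebowitz \cite{Leb}.

\begin{lemma}\label{L:split}
If $\Var W\le v\le1$, then
\begin{gather}
g(Y)\cos\sqrt v\le\tfrac12\big(g(Y+W)+g(Y-W)+q(W)\big),\label{split}\\
\max_{|t|\le1}g(Y+tW)\le2\max_\pm g(Y\pm W)+q(W).\label{segment}
\end{gather}
\end{lemma}

\begin{proof}
We have $W(U)W(U')=W(\xi)^2-W(\xi')^2$ and
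\[
2\cos\tfrac{Y(U)}2\cos\tfrac{Y(U')}2=\cos Y(\xi)+\cos Y(\xi').
\]
Expanding and using independence gives
\[
0\le[W\cos\tfrac Y2,W\cos\tfrac Y2]=\partial_W^2g(Y)+\Var(W)g(Y)+\phi(Y)q(W).
\]
Hence $h(t)=g(Y+tW)$ satisfies $h''+vh\ge-q(W)$. Multiply by $\sin(\sqrt v(1-|t|))/\sqrt v$, which lies in $[0,1-|t|]$, and integrate over $[-1,1]$. This gives \eqref{split}.

If $h^*=\max_{[-1,1]}h$, then $h''\ge-h^*-q(W)$. Therefore $h^*\le\max_\pm h(\pm1)+\frac12(h^*+q(W))$, which is \eqref{segment}.
\end{proof}

The second lemma uses integrality. It is a local comparison of influences in the spirit of \cite{AG}; compare also \cite{MMP}.

\begin{lemma}\label{L:local}
If $Y=\sum_{\alpha\in F}t_\alpha\ell_\alpha$ with $F\subset\cE(Q)$, then $g(Y)\le C\sum_{\alpha\in F}q(\ell_\alpha)$, where $C$ depends only on $|F|$ and $\beta_0$.
\end{lemma}

\begin{proof}
By periodicity we may assume $|t_\alpha|\le\pi$. For all such $Y$, Lemma~\ref{L:basic} gives $\phi(Y)\ge\phi_*:=e^{-\pi^2|F|/(2\beta_0)}$. Let $g^*$ be the maximum of $g$ over these $Y$. Expanding gives
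\[
[W,\sin Y]=2(\phi\,\partial_Wg-g\,\partial_W\phi)(Y)=2\phi(Y)^2\,\partial_W(g/\phi)(Y).
\]
By Cauchy--Schwarz and periodicity, the left side has modulus at most $\sqrt{2q(W)g(2Y)}\le\sqrt{2q(W)g^*}$. Integrating along the segment from $0$ to $Y$, with $g(0)=0$, gives $g(Y)\le\phi_*^{-2}\sqrt{q(Y)g^*}$. At a maximiser, this yields
\[
g^*\le\phi_*^{-4}q(Y)\le\phi_*^{-4}\pi^2|F|\sum_{\alpha\in F}q(\ell_\alpha).\qedhere
\]
\end{proof}

\subsection{Averages of the slope}\label{S:avg}
Fix $\beta_0>0$ and $0<\mu<4\log2$. Choose an even integer $N$ so large that
\begin{equation}\label{N}
\eps_N:=\frac{16\pi^2}{N\beta_0}\le1,\qquad
\theta:=\frac14e^{(1+\eps_N)\mu/2}<1.
\end{equation}
\emph{Level} $k\ge0$ consists of the indices $2Nk<j\le2N(k+1)$. Put $z_j=2^ke_1$ for the first $N$ of them, and $z_j=2^ke_2$ for the others. Starting from $Y_0=2\pi s$, define
\[
Y_j(x)=\frac{Y_{j-1}(x+z_j)+Y_{j-1}(x)}2,\qquad
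W_j(x)=\frac{Y_{j-1}(x+z_j)-Y_{j-1}(x)}2.
\]
Thus $Y_j(x)\pm W_j(x)$ are two translates of $Y_{j-1}$. Set $\bar Y_k=Y_{2Nk}$.

We have $Y_j(x)=2\pi\sum_y\rho_j(y)s(x+y)$ for a probability vector $\rho_j$. The vector $\rho_{2Nk}$ is the $N$th convolution power of the uniform law on $\{0,\dots,2^k-1\}^2$. For $k\ge1$, each of its marginals has as a convolution factor the law of
\[
2^{k-1}\mathrm{Bin}(N,\tfrac12)+\mathrm{Unif}\{0,\dots,2^{k-1}-1\}.
\]
Hence $\rho_j\le4^{1-k}/N$ for $j\ge2Nk$.

If $z_j=2^ke_i$, then $W_j(x)=\sum_yw_j(y)\ell_{1i}(x+y)$, where $w_j/\pi$ is a sum of $2^k$ translates of $\rho_{j-1}$. For $\beta\ge\beta_0$ and $j$ in level $k\ge1$, Gaussian domination gives
\begin{equation}\label{small}
\|w_j\|_1=\pi2^k,\qquad\Var W_j(x)\le\frac{\eps_N}4,\qquad
\Var\big(\bar Y_k(x+y)-\bar Y_k(x)\big)\le4^{-k}|y|_1^2.
\end{equation}

Let $R\subset Q$ be a square. Call $x$ \emph{$j$-admissible} if $x+\supp\rho_j\subset R^-$. Put
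\[
G_j=\sum_{x\ j\text{-admissible}}g(Y_j(x)),\qquad\cG_J=4^{-J}G_{2NJ}.
\]
Our hypothesis on $(Q,R,J)$ is that there are numbers $v_j\le\eps_N/4$, for $2N<j\le2NJ$, such that
\begin{equation}\label{H}
\begin{gathered}
\Var W_j(x)\le v_j\quad\text{for all $j$-admissible }x,\\
\sum_{j=2Nk+1}^{2NJ}v_j\le\mu(J-k)+A\quad\text{for }1\le k<J.
\end{gathered}
\end{equation}
If \eqref{H} holds at some $\beta$, then it holds at every larger $\beta$.

\begin{proposition}\label{P:chain}
Under \eqref{H}, we have $\cG_J\le C\cD$, where $C$ depends only on $\beta_0,\mu,N,A$.
\end{proposition}

\begin{proof}
Lemma~\ref{L:local} gives $G_{2N}\le C\cD$. Let $j$ be in level $k\ge1$. If $x$ is $j$-admissible, then $x$ and $x+z_j$ are $(j-1)$-admissible. Since $q$ is a non-negative quadratic form, $\sum_xq(W_j(x))\le\|w_j\|_1^2\cD$. Summing \eqref{split} over $x$ therefore gives
\[
G_j\cos\sqrt{v_j}\le G_{j-1}+\tfrac12\pi^24^k\cD.
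\]
We have $-\log\cos\sqrt v\le(1+v)v/2$ on $[0,1]$. So the product of $1/\cos\sqrt{v_j}$ over levels $k,\dots,J-1$ is at most $e^A(4\theta)^{J-k}$. Iterating, we obtain
\[
G_{2NJ}\le C\cD\sum_{k=1}^J(4\theta)^{J-k}4^k\le C4^J\cD.\qedhere
\]
\end{proof}

\begin{corollary}\label{C:phase}
Assume \eqref{H} at $\beta_1\ge\beta_0$, and let $\beta_2>\beta_1$. Suppose that every $x$ with $|x-x_0|_\infty\le2^J$ is $2NJ$-admissible. Then $\phi(\bar Y_J(x_0))\ge c$ for all $\beta\ge\beta_2$, where $c>0$ does not depend on $Q,R,J,x_0$.
\end{corollary}

\begin{proof}
Take $Z=\cos\bar Y_J(x_0)$ and $\beta\ge\beta_1$. If $\E Z\le1/2$, then $\Var Z\ge1/4$ by \eqref{varcos}. By \eqref{small},
\[
g(\bar Y_J(x))\ge\Var Z-\sqrt{\Var(\bar Y_J(x)-\bar Y_J(x_0))}\ge\tfrac18
\quad\text{if }|x-x_0|_1\le2^J/8.
\]
Hence $\cG_J\ge c$. Proposition~\ref{P:chain} shows that $\frac d{d\beta}\E Z\ge c$ as long as $\E Z\le1/2$. Since $\E Z$ is positive and non-decreasing, the claim follows.
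\end{proof}

The next lemma relates \eqref{H} to the effective temperature. It is proved in Appendix~\ref{A:free}.

\begin{lemma}\label{L:level}
Given $\beta$, $N$ and $\eps>0$, there is $K_0$ such that
\[
\limsup_{k\to\infty}\sum_{j\text{ in level }k}\Var^\fr_{\beta,\Lambda_{K_02^k}}W_j(0)\le\pi T(\beta)\log2+\eps.
\]
\end{lemma}

\section{Proofs of Theorems~\ref{T:free} and~\ref{T:locked}}\label{S:upper}

\begin{proposition}\label{P:gap}
Suppose that $T(\beta_0)<4/\pi$, and let $\beta>\beta_0$. Then $B_\beta=0$, and there is $C$ such that
\begin{equation}\label{freesusc}
\Var^\fr_{\beta,Q}\langle f,s\rangle\le C\|f\|_2^2
\end{equation}
for every square $Q$ and every $f:Q^-\to\R$ with zero sum.
\end{proposition}

\subsection{Proof of the theorems using Proposition~\ref{P:gap}}
Let $\beta>\beta_c$. The proposition applies with any $\beta_0\in(\beta_c,\beta)$. In particular, $T(\beta)=0$.

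Under zero boundary conditions, we can give $f$ zero sum by spreading the opposite mass over many distant sites. This leaves $\langle f,s\rangle$ unchanged and at most doubles $\|f\|_2$. Comparison with a large free square proves \eqref{susc} for $i=1$, and symmetry gives $i=2$.

A unit flow from $0$ to $x$ writes $m(x)-m(0)$ as $\sum_i\langle f_i,D_im\rangle$, and there is such a flow with $\sum_i\|f_i\|_2^2\le C\log(2+|x|)$. This bounds $V_{\beta,L}(x)$. Taking $x$ just outside $\Lambda_L$ completes the proof of Theorem~\ref{T:locked}.

For $h_L$, use the electrical flow in $\Lambda_L$ that carries mass $1/4$ from the origin to each corner. Its energy is $O(\log L)$, and each of its components has zero sum by reflection symmetry. So \eqref{freesusc} gives the logarithmic bound in Theorem~\ref{T:free}.

Theorem~\ref{T:locked} and \eqref{CDH} imply $\beta_c>0$. By left-continuity, $T\ge4/\pi$ on $(0,\beta_c]$. Since $T(\beta)\le1/\beta$, we get $\beta_c\le\pi/4$.

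It remains to estimate $h_L$ for $\beta\le\beta_c$. On $\{-L,\dots,L\}$, let $\mathsf p=\delta_0$ and $\mathsf c=\frac12(\delta_L+\delta_{-L})$, and let $\mathsf u$ be the uniform law. The coefficients of $h_L$ are
\[
\mathsf p\otimes\mathsf p-\mathsf c\otimes\mathsf c
=(\mathsf p-\mathsf c)\otimes\mathsf u+\mathsf u\otimes(\mathsf p-\mathsf c)
+(\mathsf p-\mathsf c)\otimes(\mathsf p-\mathsf u)+(\mathsf c-\mathsf u)\otimes(\mathsf p-\mathsf c).
\]
Summing by parts twice gives $h_L=\sum_\alpha\tau^{(L)}_\alpha\ell_\alpha$. The functions $\tau^{(L)}(\lfloor L\,\cdot\rfloor)$ are uniformly bounded and converge in $L^2$ to some $\tau$ supported in $[-1,1]^2$. Gaussian domination gives the upper bound.

Testing on quadratic polynomials shows that the symmetric part of $\int\tau$ is $-I/2$. Let $X$ be $X_{2L+1}(I)$, translated to $\Lambda_L$. For every $t\in\R$, Lemma~\ref{L:cut} gives
\[
\limsup_{L}\Var(X+th_L/L)\le\int_{[-1,1]^2}B_\beta(\tfrac12I+t\tau)
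=B_\beta(I)-\tfrac t2B_\beta(I)+O(t^2).
\]
Since $\Var X\to B_\beta(I)$, letting $t\to0$ from both sides gives $\Cov(X,h_L/L)\to-B_\beta(I)/4$. By the definition of $T$, we have $B_\beta(I)\ge T(\beta)\ge4/\pi$. Cauchy--Schwarz now gives
\[
\liminf_L\Var(h_L/L)\ge B_\beta(I)/16\ge1/(4\pi).
\]
This proves Theorem~\ref{T:free}.\qed

\subsection{Proof of Proposition~\ref{P:gap}}
For a square $Q$, let $\bar s_\sigma$ be the average of $s$ over the side $\sigma$ of the rectangle $Q^-$. We use the following finite-size criterion, proved in Appendix~\ref{A:contour}.

\begin{lemma}\label{L:contour}
For each $\beta>0$ there are $\delta>0$ and $n_0$ with the following property. Suppose that, for some $n\ge n_0$, the four side averages lie within $\delta$ of a common integer with $\Pp^\fr_{\beta,Q_n}$-probability at least $1-\delta$. Then \eqref{freesusc} holds.
\end{lemma}

Choose $\mu\in(\pi T(\beta_0)\log2,\,4\log2)$, and then $N$ as in \eqref{N}. By Lemma~\ref{L:level} and cutting, there are $K_0\ge2N+2$ and $A$ such that \eqref{H} holds at $\beta_0$ for
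\[
Q=\Lambda_{2K2^J},\qquad R=\Lambda_{K2^J},\qquad K\ge K_0,\quad J\ge1.
\]
Let $n=4K2^J+1$ be the side of $Q$.

Both $\bar s_\sigma$ and $\bar Y_J(0)/(2\pi)$ average $s$ against a product measure with at least one factor bounded by $C_K/n$. Change this measure into the uniform one, one coordinate at a time, leaving that factor until last, and sum by parts. This writes $2\pi\bar s_\sigma-\bar Y_J(0)$ as a combination of the $\ell_{1i}$ with coefficients at most $C_K/n$. As $J\to\infty$, the rescaled coefficients converge as required in Lemma~\ref{L:cut}.

\smallskip\noindent\emph{Step 1: $B_{\beta_1}=0$ for every $\beta_1>\beta_0$.}
Take $K=K_0$. Corollary~\ref{C:phase} and \eqref{phi} give $\phi(2\pi\bar s_\sigma)\ge c$ at $\beta_1$, uniformly in $J$.

Tile $Q_{kn}$ by $k^2$ squares of side $n$, where $k\ge2$. Then $kX_{kn}(e_1\otimes e_1)$ is the sum of the right side averages of the $k$ rightmost tiles, minus the sum of the left side averages of the $k$ leftmost tiles. Cutting gives
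\[
\phi\big(2\pi kX_{kn}(e_1\otimes e_1)\big)\ge c^{2k}.
\]
By Lemma~\ref{L:limit}, the left side tends to $\exp[-2\pi^2k^2B_{\beta_1}(e_1\otimes e_1)]$ as $J\to\infty$. Since $k$ is arbitrary, $B_{\beta_1}(e_1\otimes e_1)=0$.

The corresponding combination of top and bottom averages differs from $kX_{kn}(e_1\otimes e_2)$ by a functional of variance $O(k^2/n)$. Hence $B_{\beta_1}(e_1\otimes e_2)=0$ too. By symmetry, $B_{\beta_1}=0$.

\smallskip\noindent\emph{Step 2: the finite-size criterion.}
Fix $\beta_1\in(\beta_0,\beta)$ and $K\ge K_0$. Step 1 and Lemma~\ref{L:cut} show that, as $J\to\infty$,
\begin{equation}\label{flat}
\Var(2\pi\bar s_\sigma-\bar Y_J(0))\to0,\qquad
\max_x\Var(\bar Y_J(x)-\bar Y_J(0))\to0.
\end{equation}
Here $x$ ranges over the $2NJ$-admissible points, and the maximum is handled by passing to subsequences along which $x/2^J$ converges. By monotonicity, the convergence is uniform over inverse temperatures at least $\beta_1$.

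Take $Z=\cos\bar Y_J(0)$. There are at least $K^24^J$ admissible points, so Proposition~\ref{P:chain} gives
\[
K^2(\Var Z-o(1))\le\cG_J\le C\cD,
\]
with $C$ independent of $K$. The integral of $\cD$ over $[\beta_1,\beta]$ is at most $2$. So at some point of this interval, $\Var Z\le C/K^2+o(1)$. By \eqref{varcos} and monotonicity, $\E Z\ge1-C/K-o(1)$ at $\beta$.

Take first $K$ and then $J$ large. Together with \eqref{flat}, this verifies the hypothesis of Lemma~\ref{L:contour}.\qed

\section{Proof of the lower bound: Theorem~\ref{T:rough}}\label{S:lower}

We prove the theorem at an inverse temperature $\beta_0<\beta_c$, for a given $a<a_c$. By left-continuity, we can choose $\beta_1\in(\beta_0,\beta_c)$ and numbers $\bar u,\mu$ with
\[
\bar u>\pi T(\beta_1)\log2,\qquad2a\bar u<\mu<4\log2.
\]
Note that $\bar u>\mu$, and that $\mu$ may be arbitrarily close to $4\log2$. Fix $N$ as in \eqref{N}, and define
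\[
v_j=\lim_{b\to\infty}\Var^\fr_{\beta_1,\Lambda_b}W_j(0),\qquad
u_k=\sum_{j\text{ in level }k}v_j.
\]
By cutting, the limit is non-increasing. By Lemma~\ref{L:level}, $u_k\le\bar u$ for large $k$.

\begin{proposition}\label{P:bulk}
There are $c,C>0$ such that, for all $M\ge1$,
\[
\sum_{k=\lceil2aM\rceil}^Mu_k\ge cM-C,\qquad\sum_{k=1}^Mu_k\ge\frac{\mu M}6-C.
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{T:rough} using Proposition~\ref{P:bulk}}
The first step is a quantitative form of the free-energy argument in \cite{Leb,MMP}.

Let $Q=\Lambda_{L+2}$, and let $F$ be the set of the $O(L)$ terms that involve only heights in $Q\setminus\Lambda_L$. The event $E=\{\ell_\alpha=0\text{ for all }\alpha\in F\}$ says that $m$ is affine on this frame. Hence the free law conditioned on $E$ is the zero-boundary law. Fourier inversion and \eqref{phi} give $\Pp^\fr_{\beta,Q}(E)\ge e^{-\pi^2|F|/(2\beta)}$. Moreover,
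\[
\frac d{d\beta}\log\Pp^\fr_{\beta,Q}(E)=\frac12\sum_{\alpha\in\cE(Q)}\mathsf d(\ell_\alpha),
\qquad\mathsf d:=\Var^\fr_{\beta,Q}-\Var^0_{\beta,L}.
\]
So there is $\beta\in[\beta_0,\beta_1]$ at which $\sum_\alpha\mathsf d(\ell_\alpha)\le CL$.

The quadratic form $\mathsf d$ is non-negative. For $j$ in level $k$, the sum of $\mathsf d(W_j(x))$ over the translates contained in $Q$ is therefore at most $C4^kL$. Put $M=\lfloor\frac12\log_2L\rfloor$. Monotonicity in $\beta$ gives, uniformly over $1\le k\le M$,
\begin{equation}\label{transfer}
\sum_{x\in\Z^2}\E^0_{\beta_0,L}[W_j(x)^2]\ge(4-o(1))L^2v_j-C4^kL.
\end{equation}
At most $(4+o(1))L^2$ summands are non-zero, and the same is true for $Y_j$.

By the parallelogram law,
\[
\sum_xY_{j-1}(x)^2=\sum_xY_j(x)^2+\sum_xW_j(x)^2.
\]
Let $M_0$ be either $1$ or $\lceil2aM\rceil$, and put $\Sigma=\sum_{k=M_0}^Mu_k$. In both cases $\Sigma\to\infty$. Summing \eqref{transfer} over levels $M_0,\dots,M$ produces a point $x$ with
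\[
\E^0_{\beta_0,L}[\bar Y_{M_0}(x)^2]\ge(1-o(1))\Sigma.
\]
For $1\le r\le C2^{M_0}$, the estimate \eqref{small} shows that $\bar Y_{M_0}(x)$ is within $O(1)$, in $L^2$, of
\[
\frac1r\sum_{b=0}^{r-1}\bar Y_{M_0}(x+be_1)
=\frac{2\pi}r\sum_y\rho_{2NM_0}(y)\big(m(x+y+re_1)-m(x+y)\big).
\]
Each increment on the right has variance at most $V_{\beta_0,3L}(re_1)$, by monotonicity in the domain. Hence
\begin{equation}\label{axis}
V_{\beta_0,3L}(re_1)\ge(1-o(1))\frac{r^2}{4\pi^2}\Sigma.
\end{equation}
Take $M_0=r=1$, use the second bound of Proposition~\ref{P:bulk}, and let $\mu\uparrow4\log2$. This proves the first part of \eqref{rough2}.

Next take $M_0=\lceil2aM\rceil$. Then \eqref{axis} gives $V_{\beta_0,3L}(re_1)\ge cr^2\log L$ for $r\le CL^a$ and large $L$. For a general $x$, symmetry lets us assume $x_1\ge|x_2|$. Passing from $0$ to $2x_1e_1$ through $x$, and using reflection and monotonicity in the domain, gives
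\[
V_{\beta_0,L}(2x_1e_1)\le4V_{\beta_0,2L}(x).
\]
Similarly, $V_{\beta_0,L}(x)\le4\E^0_{\beta_0,2L}[m(0)^2]$. This proves the lower bounds in \eqref{rough1}, since finitely many $L$ can be absorbed into $c$.

For the upper bound, express $D_im(y)$ through its gradient, using a unit flow from $y$ to the exterior of $\Lambda_{L+1}$ with energy $O(\log L)$. Then apply Gaussian domination and sum along a path from $0$ to $x$.

Finally, Proposition~\ref{P:bulk} gives infinitely many $j$ with $v_j\ge c$. For such a $j$, in level $k$, take $L=C_14^k$ with $C_1$ a large constant. By \eqref{transfer}, some $W_j(x)$ has variance at least $c/2$. As a combination of heights, $W_j(x)$ has coefficients of $\ell^1$-norm at most $2\pi\|D_1\rho_{j-1}\|_1\le C2^{-k}$. Hence $\E^0_{\beta_0,2L}[m(0)^2]\ge c'4^k$. This proves the second part of \eqref{rough2}.\qed

\subsection{Proof of Proposition~\ref{P:bulk} using Lemma~\ref{L:calm}}
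Call $J\ge1$ \emph{calm} if $\sum_{i=k}^{J-1}u_i\le\mu(J-k)$ for all $1\le k<J$. Call it \emph{very calm} if this holds with $\mu/6$ in place of $\mu$.

\begin{lemma}\label{L:calm}
\textup{(a)} There is $c>0$ such that $u_J\ge c$ for every calm $J$.

\textup{(b)} Only finitely many $J$ are very calm.
\end{lemma}

We count records, as in Pliss's lemma. Put $S_J=\sum_{i=1}^{J-1}(\mu-u_i)$. Then $J$ is calm exactly when $S_J=\max_{k\le J}S_k$. Let $M_0=\lceil2aM\rceil$ and $\Sigma=\sum_{k=M_0}^Mu_k$, and let $P$ be the number of calm $J$ in $(M_0,M]$.

The increments of $S$ are at most $\mu$, and all but finitely many are at least $\mu-\bar u$. Therefore
\[
\mu P\ge S_M-\max_{k\le M_0}S_k
\ge\mu(M-M_0)-\Sigma-(\bar u-\mu)M_0-C
\ge(\mu-2a\bar u)M-\Sigma-C.
\]
By (a), $\Sigma\ge cP$, and the first bound follows.

By (b), the sequence $\sum_{i=1}^{J-1}(\mu/6-u_i)$ has finitely many records. It is therefore bounded above, which is the second bound.\qed

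\subsection{Proof of Lemma~\ref{L:calm}}
Fix $M$ and $\eps\in(0,1)$. The constants $c,C$ below depend on neither. Choose $b$ so large that the numbers $\tilde v_j=\Var^\fr_{\beta_1,\Lambda_b}W_j(0)$ satisfy
\[
\sum_{j\le2N(M+1)}(\tilde v_j-v_j)\le\eps.
\]
Take $Q=Q_n$ with $n$ large, and $R=\{x:x+\Lambda_b\subset Q\}$. By cutting, every calm $J\le M$ satisfies \eqref{H} at $\beta_1$, with the numbers $\tilde v_j$ and $A=1$.

Let $X=X_n(e_1\otimes e_1)$ and $Z=-X^2$. We have $B_{\beta_c}(e_1\otimes e_1)>0$, since otherwise $\Gamma_{\beta_c}(p)$ would vanish whenever $p_1\ne0$. Fix $\beta_2\in(\beta_1,\beta_c)$. The integral of $\cD$ over $[\beta_2,\beta_c]$ is at most $2/\beta_2$. So for each large $n$ we can choose $\beta\in[\beta_2,\beta_c]$ with
\begin{equation}\label{choice}
\cD\le C,\qquad\Var X\ge c.
\end{equation}
We work at this $\beta$. By Proposition~\ref{P:chain}, $\cG_J\le C$ for every calm $J\le M$.

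\smallskip\noindent\emph{Step 1: a lower bound on the influences.}
Let $J\le M$ be calm and $l\in\{1,2^J\}$. Put
\[
W(x)=\tfrac12\big(\bar Y_J(x+le_1)-\bar Y_J(x)\big).
\]
Let $S$ be the rectangle of those $x$ for which all of $x+\Lambda_{2^{J+1}}$ is $2NJ$-admissible. On $S$ we have $\Var W(x)\le v\le1$, where $v=4^{-J}$ if $l=1$, and $v=\tilde v_{2NJ+1}$ if $l=2^J$. We claim that, for large $n$,
\begin{equation}\label{hol}
v\,(4^J\cG_J+l^2\cD)\ge c\,l^2.
\end{equation}

By Corollary~\ref{C:phase} and \eqref{phi}, $\phi(\bar Y_J(x)+tW(x))\ge c$ for $x\in S$ and $0\le t\le2$. Put $\psi=\partial_X\log\phi$. Since $g=\partial_X^2\phi+\Var(X)\phi$, we have
\begin{equation}\label{M}
\mathsf M_Y(X,X)+\psi(Y)^2=\frac{g(Y)}{\phi(Y)},\qquad
\mathsf M_Y(W,W)\le\frac{2\Var W}{\phi(Y)}.
\end{equation}
The definition of $\mathsf M$ gives
\[
\psi(\bar Y_J(x+le_1))-\psi(\bar Y_J(x))+2\Cov(X,W(x))
=\int_0^2\mathsf M_{\bar Y_J(x)+tW(x)}(X,W(x))\,dt.
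\]
Sum this identity over $x\in S$, and let $n\to\infty$ with $M$ and $b$ fixed.

The terms in $\psi$ telescope to $O(n)$ boundary terms. By \eqref{M}, the squares of these terms sum to at most $C4^J\cG_J$, so their total is $O(\sqrt n)$.

Next, $\sum_{x\in S}W(x)-\pi lnX$ is a combination of $O(n)$ terms $\ell_\alpha$ with bounded coefficients. Hence the covariance terms sum to $2\pi ln\Var X+O(\sqrt n)$.

Finally, Cauchy--Schwarz for $\mathsf M$, together with \eqref{M} and \eqref{segment}, bounds the integral by
\[
C\sqrt v\,\big[g(\bar Y_J(x))+g(\bar Y_J(x+le_1))+q(W(x))\big]^{1/2}.
\]
Since $\sum_xq(W(x))\le\pi^2l^2\cD$, the integrals sum to at most $Cn\sqrt{v(4^J\cG_J+l^2\cD)}$. Dividing by $n$ and using \eqref{choice} proves \eqref{hol}.

With $l=2^J$, the bound \eqref{hol} gives $u_J+\eps\ge c$. Letting $\eps\downarrow0$ proves (a). With $l=1$, it gives
\begin{equation}\label{Glow}
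\cG_J\ge c-C4^{-J}\qquad\text{for every calm }J\le M.
\end{equation}

\smallskip\noindent\emph{Step 2: summability over very calm scales.}
Let $J\le M$ be very calm. We repeat the proof of Proposition~\ref{P:chain}, now with steps whose coefficients sum to zero. Start from
\[
\bar Y_J(x)=Y_j(x^1)+Y_j(x^2)-Y_j(x^3),\qquad j=2NJ,\quad x^1=x^2=x^3=x.
\]
For even $j$, lower all three indices to $j-2$ by three moves $Y\mapsto Y\pm W$ with independent fair signs. The successive choices of $W$ are
\[
W_j(x^1)-W_j(x^3),\qquad W_j(x^2)-W_{j-1}(x^3),\qquad W_{j-1}(x^1)-W_{j-1}(x^2).
\]
Each move lowers the indices of the two summands involved and shifts each of their positions by $0$ or $z_j=z_{j-1}$. The $x^i$ always denote the current positions. Stop at $j=2N$. The law of the offsets $x^i-x$ does not depend on $x$.

The three variances are at most $4\tilde v_j$, $2\tilde v_j+2\tilde v_{j-1}$ and $4\tilde v_{j-1}$. Each of these is at most $\eps_N$, and their sum is $6(\tilde v_j+\tilde v_{j-1})$. Since $J$ is very calm, the factors lost in \eqref{split} over levels $k,\dots,J-1$ multiply to at most $C(4\theta)^{J-k}$.

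Write $q(\sum_\alpha t_\alpha\ell_\alpha)=\|\sum_\alpha t_\alpha\mathbf u_\alpha\|^2$ for Euclidean vectors $\mathbf u_\alpha$, and set $\mathbf u_\alpha=0$ outside $\cE(Q)$. Plancherel's identity gives a measure $\nu$ on $[-\pi,\pi]^2$, of mass at most $\cD$, such that
\[
\sum_xq\Big(\sum_yw(y)\ell_{1i}(x+y)\Big)\le\int|\hat w|^2\,d\nu
\]
for every finitely supported $w$ and $i\in\{1,2\}$. The sum is over the translates contained in $Q$.

For a move in level $k$, the kernel $w$ is a difference of two non-negative kernels of equal mass $\pi2^k$. Both are supported within distance $C2^J$ of the origin, and both have $\rho_{2Nk}$ as a convolution factor. Consequently,
\[
|\hat w(p)|\le C2^k\chi_{J,k}(p),\qquad
\chi_{J,k}(p)=\min\{1,\,2^J|p|,\,(2^k|p|)^{-1}\}.
\]
Iterate \eqref{split}, apply Lemma~\ref{L:local} to the final functional, and sum over $x$. This gives
\[
\cG_J\le C\theta^J\cD+C\sum_{k=1}^{J-1}\theta^{J-k}\int\chi_{J,k}^2\,d\nu.
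\]
For every $p$ and $i\ge1$, we have $\sum_J\chi_{J,J-i}(p)^2\le Ci$. So the sum of $\cG_J$ over very calm $J\le M$ is at most $C\cD\le C$. By \eqref{Glow}, the number of such $J$ is bounded independently of $M$. This proves (b).\qed

\appendix
\section{Discrete Gaussians: proof of Lemma~\ref{L:basic}}\label{A:gauss}

(a) Each listed function satisfies $F(\xi)-F(\xi')=-f(U)f(U')$, where $f$ is $\sqrt2\sin(Y/2)$, $X$ or $\sqrt2\sinh(X/2)$. By \eqref{dup},
\[
2\Cov(F_1,F_2)=\E[(f_1f_2)(U)\,(f_1f_2)(U')]\ge0.
\]
Monotonicity in $\mathsf Q$ follows by differentiating along $\mathsf Q+t\sum_iX_i^2$. The indicator of a sublattice $\cL'$ is the Haar average of the characters of $\cL/\cL'$, and hence an average of functions $\cos Y$. So it too has non-negative covariance with each listed function.

(b) Poisson summation on the span of $\cL$ writes $\phi$ as a ratio of sums of positive Gaussians. Expanding and applying (a) to $(\xi,\xi')$ gives
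\[
2\phi(Y)^2\mathsf M_Y(X,X)=-\Cov\big(X(U)^2,\cos Y(U')\big)\ge0.
\]
Thus $\log\phi+\frac12\Var$ is convex. The same calculation with $\cosh$ shows that $X\mapsto\log\E e^X-\frac12\Var X$ is convex. Both functions are even and vanish at zero, which gives the first two bounds in \eqref{phi}. The third follows from midpoint convexity and $\phi(Y-W)\le1$. By \eqref{dup},
\[
\phi(2Y)=\E[\cos Y(U)\cos Y(U')]\ge(\E\cos Y(U))^2=\phi(Y)^4,
\]
which implies \eqref{varcos}.

(c) Project $w$ onto the span of $\cL$ and complete the square. By Poisson summation, a shifted Gaussian lattice sum is at most the centred one. This gives the second inequality, and the first is contained in \eqref{phi}.\qed

\section{Free squares}\label{A:free}

\begin{lemma}\label{L:limit}
The limit $B_\beta(\tau)$ exists, and $X_n(\tau)$ converges in law to a centred Gaussian with this variance. The function $T$ is non-increasing and left-continuous, and $T(\beta)\le1/\beta$.
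\end{lemma}

\begin{proof}
Write $B^n(\tau)=\Var X_n(\tau)$. Cut $Q_{n'}$ into $\lfloor n'/n\rfloor^2$ tiles of side $n$ and a remainder. With $\eta=C\beta^{-1}|\tau|^2(1/n+n/n')$, this gives
\[
B^{n'}(\tau)\le B^n(\tau)+\eta,\qquad
\log\E e^{tX_{n'}(\tau)}\le(n'/n)^2\log\E e^{t(n/n')X_n(\tau)}+t^2\eta.
\]
The first inequality shows that $B^n(\tau)$ converges to $\inf_n[B^n(\tau)+C|\tau|^2/(\beta n)]$. The second gives $\limsup_{n'}\log\E e^{tX_{n'}(\tau)}\le t^2B_\beta(\tau)/2$. The matching lower bound is \eqref{phi}.

The infimum formula shows that $B_\beta(\tau)$, and hence $\Gamma_\beta(p)$, is upper semicontinuous in $\beta$. Being non-increasing, they are left-continuous. For $|p|=1$, the choice $\tau=p\otimes p$ gives $\Gamma_\beta(p)\le1/\beta$. Dominated convergence completes the proof.
\end{proof}

\begin{lemma}\label{L:cut}
Let $X^{(r)}=r^{-1}\sum_\alpha\tau^{(r)}_\alpha\ell_\alpha$, where $\tau^{(r)}$ is supported in $\cE(Q^{(r)})$ for a square $Q^{(r)}$. Suppose that the matrix fields $\tau^{(r)}(\lfloor r\,\cdot\rfloor)$ converge to $\tau$ in $L^2(\R^2)$ along a sequence $r\to\infty$. Then
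\[
\limsup_r\Var^\fr_{\beta,Q^{(r)}}X^{(r)}\le\int B_\beta(\tau(y))\,dy.
\]
\end{lemma}

\begin{proof}
Tile $\Z^2$ by squares of side $n$. On each tile contained in $Q^{(r)}$, replace $\tau^{(r)}$ by its average and keep the terms that lie in that tile. Discard all other terms. By the $L^2$ convergence and Gaussian domination, the variance of the change has upper limit at most $C\|\tau\|_2^2/(\beta n)$. By cutting and Jensen's inequality, the new functional has variance at most $\int B^n(\tau^{(r)}(\lfloor ry\rfloor))\,dy$. Let $r\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:level}]
Let $r=2^k$ and $j=2Nk+l$ with $1\le l\le2N$, and write $z_j=re_i$. As $k\to\infty$, the functions $r^2\rho_j(\lfloor r\,\cdot\rfloor)$ and $rw_j(\lfloor r\,\cdot\rfloor)$ converge in $L^2$ to compactly supported functions $\rho^l$ and $w^l$. If $\rho^0$ is the $N$th convolution power of $\mathbf 1_{[0,1]^2}$, then
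\begin{gather*}
|\hat\rho^l|^2=\cos^2(p_i/2)|\hat\rho^{l-1}|^2,\qquad\hat\rho^{2N}(p)=\hat\rho^0(2p),\\
p_i^2|\hat w^l|^2=4\pi^2\big(|\hat\rho^{l-1}|^2-|\hat\rho^l|^2\big).
\end{gather*}
Thus $W_j(0)$ has limiting coefficient field $w^l\,e_1\otimes e_i$.

For $\chi\in C_c^\infty(\R^2)$ and $t\in\{1,2\}$, we have
\[
\sum_x\chi(x/r)(D_2\ell_{1t}-D_1\ell_{2t})(x)=0.
\]
So in a square $\Lambda_{K_0r}$ with $K_0$ large, we may add $\nabla^\perp\chi$ to either column of the limiting field without changing $W_j(0)$. These additions are dense among the real $L^2$ fields whose Fourier transform has the form $p^\perp\otimes b(p)$.

The form $B_\beta$ vanishes on antisymmetric matrices. Together with the matrices $p^\perp\otimes b$, these span $\{\sigma:p\cdot\sigma p=0\}$. Hence
\[
\inf_bB_\beta(e_1\otimes e_i+p^\perp\otimes b)=p_1^2p_i^2\Gamma_\beta(p).
\]
Apply Lemma~\ref{L:cut} and Plancherel's identity, and minimise pointwise in $p$. For $K_0$ large, we obtain
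\[
\limsup_k\Var W_j(0)\le\frac1{4\pi^2}\int p_1^2p_i^2\Gamma_\beta(p)|\hat w^l(p)|^2\,dp+\frac\eps{2N}.
\]
The function $\Gamma_\beta$ is homogeneous of degree $-4$ and symmetric in $p_1,p_2$. Summing the integrals over $l$ and using Frullani's formula in the radial variable gives
\[
\int p_1^2\Gamma_\beta(p)\big(|\hat\rho^0(p)|^2-|\hat\rho^0(2p)|^2\big)\,dp
=\log2\int_0^{2\pi}\cos^2t\;\Gamma_\beta(\cos t,\sin t)\,dt,
\]
which equals $\pi T(\beta)\log2$.
\end{proof}

\section{The contour argument: proof of Lemma~\ref{L:contour}}\label{A:contour}

Let $\delta\le1/4$ be small, to be fixed below. Put $\kappa=1/\delta$ and $n_0=8\kappa/\beta+3$. Squares of side less than $3n$ are covered by Gaussian domination. Otherwise, tile $Q$ by an $M\times M$ grid of squares $t$ of side $n$, leaving a margin of width less than $n$.

Assign each $x\in Q^-$ to a nearest tile, and replace $s(x)$ by the left side average $\bar s_t$ of that tile. By Gaussian domination, this changes $\langle f,s\rangle$ by a functional of variance at most $C_n\|f\|_2^2$. So it suffices to prove
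\begin{equation}\label{coarse}
\Var\sum_tF_t\bar s_t\le C\|F\|_2^2\qquad\text{whenever }\sum_tF_t=0.
\end{equation}

\smallskip\noindent\emph{Step 1: a coarse model.}
For a bond $b=\{t,t'\}$ between adjacent tiles, let $d_b$ be the difference of the averages on their facing sides. By Cauchy--Schwarz, $d_b^2$ is at most $2/n$ times the sum of $\ell_\alpha^2$ over the terms that lie in $t\cup t'$ but in neither tile. Half the energy of these terms therefore dominates $\kappa d_b^2$.

By Lemma~\ref{L:basic}(a), the variance in \eqref{coarse} increases if we pass to the following model. Each tile carries a free configuration $\omega_t\in\cL_t$ and an integer $s(x_t)$, its slope at a fixed site $x_t$. The integers are taken modulo a common shift. The only interaction between tiles is the weight $\prod_be^{-\kappa d_b^2}$.

Let $k_t$ be the integer nearest to $\bar s_t$, with ties broken towards $s(x_t)$. The side averages of $t$ are $k_t+\eta_{t,\sigma}$, where each $\eta_{t,\sigma}$ is an odd function of $\omega_t$. For the left side we write $\eta_t$, so that $|\eta_t|\le1/2$. Differences of side averages have coefficients $O(1/n)$ in the $\ell_\alpha$. By Gaussian domination, each moment of $\eta_{t,\sigma}$ under the free law is thus bounded uniformly in $n$.

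Call $t$ \emph{good} if $\max_\sigma|\eta_{t,\sigma}|\le\delta$. By hypothesis, this has free probability at least $1-\delta$. Write
\[
e^{-\kappa d_b^2}=e^{-4\delta}\mathbf 1_{\{\nabla_bk=0,\ t\text{ and }t'\text{ good}\}}+r_b.
\]
Then $r_b\ge0$. Expand the product over bonds, and call $b$ \emph{open} if $r_b$ is chosen. Define
\[
\bar r_b=\sum_{j\in\Z}(1+|j|)^2\,r_b\big|_{\nabla_bk=j}.
\]
If both tiles are good, then $\bar r_b\le4\delta+\sum_{j\ne0}(1+|j|)^2e^{-\kappa j^2/4}$. In all cases,
\[
\bar r_b\le C\big(1+\max_\sigma|\eta_{t,\sigma}|+\max_\sigma|\eta_{t',\sigma}|\big)^2.
\]
Hence, under the product of the free laws, $\|\bar r_b\|_4\le\eps(\delta)$, where $\eps(\delta)\to0$ as $\delta\to0$, uniformly in $n$.

\smallskip\noindent\emph{Step 2: clusters.}
Join two open bonds if they share a vertex or a face of the grid of tiles. Call the resulting components \emph{clusters}. The gradient $\nabla k$ vanishes on closed bonds. So its restriction to a cluster $\gamma$ sums to zero around every face, and is the gradient of an integer function $k_\gamma$.

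If $|\gamma|\le M/2$, the complement of the bounding rectangle of $\gamma$ is connected, and we take $k_\gamma=0$ there. Otherwise we take $k_\gamma=0$ at a fixed tile. In both cases $|k_\gamma|\le\sum_{b\in\gamma}|\nabla_bk|$, and $k_\gamma$ is supported in the set $N_\gamma$ of tiles within distance $4|\gamma|$ of $\gamma$. Since $F$ has zero sum,
\[
\sum_tF_t\bar s_t=\sum_\gamma X_\gamma+\sum_{t\text{ in no cluster}}F_t\eta_t,
\qquad X_\gamma=\sum_tF_tk_\gamma(t)+\sum_{t\text{ a vertex of }\gamma}F_t\eta_t.
\]

Changing the signs of $k_\gamma$ and of the $\omega_t$ at the vertices of one cluster preserves the weight. So does changing the sign of $\omega_t$ at a tile in no cluster. Given the open bonds, the summands are therefore orthogonal. The last sum contributes at most $\|F\|_2^2/4$ to the variance. Also,
\[
X_\gamma^2\le C|\gamma|^2\sum_{t\in N_\gamma}F_t^2\prod_{b\in\gamma}(1+|\nabla_bk|)^2.
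\]

If $\gamma$ is a cluster, we can erase it by removing $k_\gamma$, closing its bonds and making its tiles good. The rest of the weight is unchanged. The erased part has total weight at least $(e^{-4\delta}(1-\delta)^2)^{|\gamma|}\ge2^{-|\gamma|}$ for small $\delta$. Consequently,
\[
\E\Big[\mathbf 1_{\{\gamma\text{ is a cluster}\}}\prod_{b\in\gamma}(1+|\nabla_bk|)^2\Big]
\le2^{|\gamma|}\int\prod_{b\in\gamma}\bar r_b\prod_t\Pp^\fr_{\beta,t}(d\omega_t)
\le(2\eps(\delta))^{|\gamma|}.
\]
The last step splits the bonds into four matchings and uses H\"older's inequality.

For a given tile $t$, there are at most $C^l$ possible clusters $\gamma$ with $|\gamma|=l$ and $t\in N_\gamma$. Choosing $\delta$ small and summing over $\gamma$ proves \eqref{coarse}.\qed

\end{document}
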